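\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corol}{Corollary}
\newtheorem{defin}{Definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{claim}{Claim}
\newcommand{\whp}{{\bf whp}}
\newcommand{\eps}{\epsilon}
\newcommand{\step}[1]{\medskip\noindent{\em #1}}
\title{The sharp threshold of every spanning tree in the random graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the sharp threshold for $G(n,p)$ to contain a given spanning tree $T$, with no assumption on $T$. It is the largest of three explicit quantities. These come from isolated vertices, from clusters of vertices of atypically large degree, and from covers of $T$ by balls. In particular, $np\ge(1+\eps)\max\{\ln n,\Delta\ln\Delta\}$ suffices for any tree of maximum degree $\Delta$.
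\end{abstract}

\section{Introduction}
Given a tree $T$ on $n$ vertices, how large must $p$ be for $G(n,p)$ to contain a copy of $T$ \whp, that is, with probability tending to one? We answer this question for every $T$, up to a factor $1+o(1)$.

Krivelevich \cite{K} proved that $np\ge\frac{40}{\eps}\Delta\ln n+n^\eps$ suffices when $T$ has maximum degree $\Delta$. He also gave a caterpillar $T(n,\Delta)$ for which this has the right order when $\Delta=n^{\Theta(1)}$. Much of the later work concerns bounded degrees. The sharp threshold $\ln n/n$ was obtained by Hefetz, Krivelevich and Szab\'o \cite{HKS} for such trees with linearly many leaves or a linear bare path, and by Montgomery \cite{M1} for combs. Montgomery \cite{M2} showed that $G(n,C\ln n/n)$ contains all bounded degree spanning trees, and Cohen Antonir, Lichev and Zhukovskii \cite{CLZ} made $C$ independent of the degree. For arbitrary trees, Tran \cite{Tr}, using the theorem of Frankston, Kahn, Narayanan and Park \cite{FKNP}, proved that the threshold is at most $O(\ln n)$ times the subgraph expectation threshold. This gives the sufficient condition $np\ge C\Delta\ln n$, and locates the threshold of each tree within a logarithmic factor.

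We measure density by $d=n\ln\frac1{1-p}$, so that $d\sim np$ when $p=o(1)$. Besides isolated vertices there are two obstructions. The first is local. Let $I_x(k)=k\ln(k/x)-k+x$ for $k>x$, and $I_x(k)=0$ otherwise. A vertex of $G(n,p)$ has degree at least $k$ with probability at most $e^{-I_d(k)}$.

\begin{defin}
The {\em rarity} of a subtree $U\subseteq T$ is $\rho_x(U)=\sum_{u\in U}I_x(d_T(u))-e(U)\ln x$. Let $\alpha(T)$ be the least $x\ge1$ such that, for every $y>0$, $T$ has at most $ne^{-y}$ vertex disjoint subtrees with $\rho_x\ge y$.
\end{defin}

The second is global. Balls of radii $r_i$ in $G(n,p)$ typically miss about $n\exp(-\sum d^{r_i}/n)$ vertices.

\begin{defin}
Let $\beta(T)$ be the least $x\ge1$ with the following property. If $s\ge 1$ balls in $T$, of radii $r_1,\dots,r_s\ge1$, leave $u$ vertices uncovered, then
\begin{equation}\label{ball}
u+s\ge n\exp\left(-\max\{w,1/\ln n\}\right),\qquad\text{where } w=\sum_i x^{r_i}/n .
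\end{equation}
\end{defin}

Both conditions are preserved when $x$ increases. Put
$$d^*=d^*(T)=\max\{\ln n,\ \alpha(T),\ \beta(T)\}.$$

\begin{theorem}\label{th1}
Let $\eps>0$ be a constant and let $T$ be any tree on $n$ vertices. If $d\ge(1+\eps)d^*(T)$, then \whp\ $G(n,p)$ contains a copy of $T$.
\end{theorem}

The bound is asymptotically tight for each individual tree.

\begin{theorem}\label{th2}
Let $\eps>0$ be a constant and let $T$ be any tree on $n$ vertices. If $d\le(1-\eps)d^*(T)$, then \whp\ $G(n,p)$ contains no copy of $T$.
\end{theorem}

In terms of the maximum degree alone, we get the following.

\begin{corol}\label{cor}
If $T$ has maximum degree $\Delta$ and $np\ge(1+\eps)\max\{\ln n,\Delta\ln\Delta\}$, then \whp\ $G(n,p)$ contains a copy of $T$.
\end{corol}

The constant is best possible for all $\Delta=o(n)$, since $T(n,\Delta)$ is covered by $\lceil n/(\Delta-1)\rceil$ unit balls.

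The parameter $\alpha$ is needed when the degrees have order $\ln n$. Take a long path and attach $3\ln n$ leaves to each of two vertices at distance $(\kappa+o(1))\ln n/\ln\ln n$. Then $d^*\sim z\ln n$, where $z<3$ solves $3\ln(3/z)-3+z=\min\{1,(1+\kappa)/2\}$. As $\kappa$ goes from $0$ to $1$, $z$ falls continuously from about $1.58$ to about $1.17$. The degree sequence does not change, and $\beta$ stays bounded.

Here is an outline of the proof of Theorem \ref{th1}. Vertices of degree above the average degree of the random graph form small clusters, for which we prepare many candidate copies (Lemma \ref{clusters}). If almost all vertices of $T$ are leaves, we finish with Hall's theorem. Vertices that obstruct it are covered first by rerouting small subtrees, and (\ref{ball}) guarantees that there are enough of these. Otherwise we place the large degrees first and finish with leaves or short bare paths. In both cases some edges are only {\em virtual}. They are chosen so randomly that a further $G(n,\eps\ln n/n)$ supplies them.

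Several ingredients are borrowed. The dichotomy between leaves and bare paths, and the splitting of a vertex into slots, come from \cite{K}. Covering troublesome vertices with a reserved part of the tree is an idea of Glebov, Johannsen and Krivelevich, developed in \cite{M2}. So is the form of the Friedman--Pippenger--Haxell method used in Lemma \ref{bridge}. Applying \cite{FKNP} to the output of a randomized embedding follows Pham, Sah, Sawhney and Simkin \cite{PSSS}.

We omit rounding where it is immaterial. Section 2 contains the proofs and Section 3 some final remarks.

\section{Proofs}
Fix a small $\eps>0$ and set
$$d_0=(1+\eps)d^*,\quad D=\lceil(1+\eps)d_0\rceil,\quad b=\lceil\eps d_0\rceil,\quad\gamma=\eps/100,\quad\theta=\eps^2/100.$$
For Theorem \ref{th1} it is enough to treat $d=(1+10\eps)d_0$. Passing to a subsequence, we assume that the number of non-leaves of $T$ is either $o(n)$ or at least $\delta n$ for a constant $\delta>0$. Choose constants $\eta\gg\zeta\gg\nu\gg\mu\gg\xi$, each sufficiently small in terms of $\eps$, $\delta$ and its predecessors. The letter $c$ without an argument denotes positive constants that may depend on all of these.

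For $k\ge x'\ge x$ and $m\ge0$, elementary calculus gives
\begin{equation}\label{I}
I_x(k)\ge I_{x'}(k)+I_x(x'),\qquad I_{x+m}(k+m)\le I_x(k),\qquad I_x((1+\eps)x)\ge\eps^2x/3.
\end{equation}
A {\em giant} is a vertex of $T$ of degree above $d_0$. No subtree has $\rho_{d^*}>\ln n$. Hence all degrees are at most $3d_0$, and giants exist only if $d_0=O(\ln n)$. By (\ref{ball}), a set $S$ of $s$ non-giants satisfies
\begin{equation}\label{psi}
|N_T(S)\setminus S|\le\psi(s):=\min\{d_0s,\ n(1-e^{-d_0s/n})+n/\ln n\}.
\end{equation}
Root $T$ at a non-leaf, choosing a giant if there is one. Let $T_v$ consist of $v$ and its descendants. The {\em height} of $v$ is the depth of $T_v$.

\medskip\noindent{\bf Exposing the graph.}
Give each vertex a Poisson number of {\em main darts}, with mean $(1+6\eps)d_0$, and of {\em auxiliary darts}, with mean $\eps d_0$. Each dart hits a uniformly random vertex, and everything is independent. Our procedure {\em opens} vertices one at a time and consults only the darts of opened vertices. All remaining vertices are opened at the end. If $u$ is opened before $v$, put $uv$ in $G_1$ when some dart of $u$ hits $v$. Whatever the procedure does, $G_1\sim G(n,1-e^{-(1+7\eps)d_0/n})$. Let $G_2,G_3\sim G(n,\eps\ln n/n)$ be independent of each other and of the darts. It suffices to find $T$ in $G_1\cup G_2\cup G_3$.

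The procedure may use $G_2$, make uniformly random choices, and declare a set $E$ of pairs to be {\em virtual edges}. Its choices remain uniform if we condition on $G_1$ and $G_2$. Indeed, given $G_2$ and the whole history, including all darts of opened vertices, the pairs meeting an opened vertex are decided. The other pairs form a binomial random graph regardless of the next choice.

\begin{lemma}\label{virtual}
There is an absolute constant $K$ with the following property. Suppose that \whp\ the procedure succeeds in finding $T$ in $G_1\cup G_2\cup E$, and that for every nonempty set $S$ of pairs,
$$\Pr[\text{success and }S\subseteq E\mid G_1,G_2]\le(\eps/(Kn))^{|S|}.$$
Then \whp\ $G_1\cup G_2\cup G_3$ contains $T$.
\end{lemma}
\begin{proof}
By \cite[Theorem 1.6]{FKNP} there is an absolute $K_0$ such that, if a random set $E$ of pairs satisfies $\Pr[S\subseteq E]\le q^{|S|}$ for all $S$, then $G(n,K_0q\ln n)$ \whp\ contains a possible value of $E$. With high probability $(G_1,G_2)$ is such that success has conditional probability at least $1/2$. Condition on success and take $K=2K_0$.
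\end{proof}

We start by {\em setting aside} three disjoint random sets $Z_1,Z_2,Z_3$ of size $\mu n$, called {\em zones}. A vertex is {\em free} if it is neither opened nor set aside. It is {\em used} if it is the {\em host} (image) of a vertex of $T$. It is {\em strong} if it has at least $(1+5\eps)d_0$ main darts, and at least $\eps\mu d_0/2$ auxiliary darts in each of $Z_1$ and $Z_2$. Otherwise it is {\em weak}. On opening a vertex we look only at these counts. To {\em throw} a dart is to reveal its target. Darts are main unless stated otherwise.

By Poisson tail bounds, a newly opened vertex is weak with probability at most $e^{-2cd_0}$. So \whp\ there are at most $ne^{-cd_0}$ weak vertices, and none if $d_0>\ln^2n$. Since $d_0\ge\ln n$, \whp\ every vertex has at least $2c_1d_0$ main darts, for some $0<c_1=c_1(\eps)\le\eps$.

An opened vertex {\em recruits} by throwing darts, opening each free vertex hit, until it finds a strong one. The other darts are {\em misses}. While at most $\zeta n$ vertices are not free, a dart misses with probability at most $2\zeta$. No vertex will throw more than $4d_0$ darts, and $2^{4d_0}(2\zeta)^{c_1d_0}\le n^{-2}$. So \whp\ no vertex has more than $c_1d_0$ misses in that period. Thus every vertex can make $c_1d_0$ recruits, and a strong vertex can make $D+b$ recruits with $\eps d_0$ darts to spare.

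To {\em grow} a part of $T$, we embed it from the top down. Each vertex is put at an unused recruit of its parent's host, and a new recruit is made if there is none. A vertex starting a new component is put at a random free vertex, redrawn until it is strong. The next lemma lets us grow through giants.

\begin{lemma}\label{clusters}
The giants lie in disjoint subtrees of $T$, called {\em clusters}, with at most $n^{1-\theta}$ vertices in total and the following property. Fix any collection of clusters, and suppose that at most $\zeta n$ vertices are ever non-free while they are handled. Then \whp\ each of them can be embedded as soon as its top vertex has a strong host; the cluster of the root can be embedded at once. All hosts are strong, and the host of a giant $v$ has at least $d_T(v)+5\eps d_0$ darts. At most $n^{1-\theta/2}$ vertices are opened for this purpose, and each vertex makes at most $b$ additional recruits, which are not used for anything else.
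\end{lemma}
\begin{proof}
We may assume that giants exist, so $\ln b=\ln d^*+O(1)$. Put $\lambda=\ln b/\ln n$ and $J(v)=I_{d_0}(d_T(v))/\ln n\le1$. Working upwards, we assign values $\varphi$ to some vertices. A child $u$ of $v$ is {\em linked} to $v$ if it has a value and $\varphi(u)>-3\theta$. Call $v$ a {\em node} if it is a giant or has at least two linked children, and in that case set
$$\varphi(v)=J(v)+\theta+\sum_{u\text{ linked to }v}(\varphi(u)+4\theta).$$
If $v$ is not a node but has a linked child $u$, set $\varphi(v)=\varphi(u)-\lambda$. The clusters are the components formed by the links on the vertices with values.

Let $U_v$ be the part of a cluster in $T_v$, and suppose it has $k$ giants. It has at most $2k$ nodes, so
$$-4\theta\le\varphi(v)\le\sum_{u\in U_v}J(u)-\lambda e(U_v)+11\theta k .$$
In particular $\lambda e(U_v)=O(k)$. By (\ref{I}), each giant contributes at least $\frac{\eps^2}3\ln n$ more to $\sum I_{d^*}$ than to $\sum I_{d_0}$. Hence $\rho_{d^*}(U_v)\ge(\varphi(v)+20\theta k)\ln n$. It follows that $k=O(1)$ and $e(U_v)=O(\ln n)$. So the clusters have $(\ln n)^{O(1)}$ {\em types}, a type recording the rooted shape and the degrees of the giants. Since $d^*\ge\alpha(T)$, a type occurring $t$ times satisfies
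$$t\le n^{1-\varphi(v)-20\theta}\le n^{1-16\theta}\quad\text{for each of its vertices }v.$$
This proves the bound on the total size.

We prepare each type separately, on new vertices. For each node $v$ we construct between $n^{1-\varphi(v)+o(1)}$ and $n^{1-\theta}$ copies of $U_v$ with distinct tops, such that no vertex is in more than a fraction $q=n^{-20\theta+o(1)}/t$ of them.

Given such a family of $N$ copies, to {\em extend it by $r$ steps to size $M$} means the following. From each top, recruit a tree of depth $r$ with at most $b$ children per vertex and with $g=\lceil M/N\rceil$ vertices on its last level. This is possible if $g\le b^r$. The paths to the last levels give at least $M$ longer copies with distinct tops, and the bound $q$ still holds.

Let $v$ be a node. For each linked child $u$, take the family of the first node at or below $u$, and extend it up to $u$, to size $n^{1-\varphi(u)-4\theta}\le n^{1-\theta}$. The definition of $\varphi$ gives $g\le b^r$. Now open $n^{1-\theta}$ random free vertices. Accept those that are strong, have enough darts to host $v$, and have a $G_2$-neighbor among the tops of each extended family. By (\ref{I}) and Stirling's formula, the conditions on darts hold with probability at least $n^{-J(v)+o(1)}$. So the vertices are accepted independently with probability at least $n^{\theta-\varphi(v)+o(1)}$. Each accepted vertex picks a random neighbor among the tops of each family, and by symmetry these picks are independent and uniform. By Chernoff's inequality we obtain $N\ge n^{1-\varphi(v)+o(1)}\ge1/q$ copies, with no vertex in more than $2qN+\ln^2n$ of them. There are only boundedly many nodes, so the factor $n^{o(1)}$ in $q$ absorbs these losses.

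For the cluster of the root, take any copy. Any other cluster has a top $o$ at some distance $r$ above its first node $v$, with $r\lambda\ge\varphi(v)+3\theta$. Let $r'=\lceil2\theta/\lambda\rceil$, and extend the family of $v$ by $r-r'-1$ steps to size $n^{1-\theta}$. When $o$ has a host, recruit from it a new complete $b$-ary tree of depth $r'$. Earlier clusters of this type meet a fraction $O(tq\ln n)=o(1)$ of the extended copies. So with probability $1-\exp(-n^{\theta+o(1)})$, an edge of $G_2$ joins the last level of the new tree to the top of an untouched copy. This embeds the cluster. No pair of $G_2$ is examined twice, and $n^{1-\theta+o(1)}$ vertices are opened in all.
\end{proof}

From now on, growing includes the use of Lemma \ref{clusters}. Next come two expansion estimates.

\begin{lemma}\label{hall}
{\rm(i)} Let $|Q|\ge(1-\zeta)n$, and let each of at most $n$ vertices throw $D$ new darts. Then \whp\ every set of $s$ throwers hits at least $\min\{\psi(s),(1-\eta)n\}$ vertices of $Q$.

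{\rm(ii)} Let disjoint groups of new darts have sizes $n\lambda_z$. Then \whp\ the following holds for every $y\le\eta n$. If $a=\ln(n/y)$ and $\sum_z\min\{\lambda_z,1/(ya)\}\ge(1+\eps/2)a$, then every $y$-set is hit by more than $2y$ groups.
\end{lemma}
\begin{proof}
(i) Let $\chi=\chi(\eps)$ be small. If $sD\le\chi n$, failure requires $\eps sD/2$ darts to land outside $Q$ or on an earlier target. This has probability at most $2^{sD}(\zeta+\chi)^{\eps sD/2}\le n^{-2s}$. For larger $s$, by monotonicity it is enough to treat $s\le\lceil n\ln(1/\eta)/d_0\rceil$, and there are $e^{o(n)}$ such sets. The expected number of vertices of $Q$ hit is at least $(1-\zeta)n(1-e^{-sD/n})$, which exceeds the target by $\Omega(n)$. The indicators of being hit are negatively associated, so failure has probability $e^{-\Omega(n)}$.

(ii) The number $Z$ of groups hitting a given $y$-set is a sum of independent indicators, with mean at least $(1-1/a)(1+\eps/2)ay$. Also $\Pr[Z\le2y]\le a^{2y}\,\mathbb E a^{-Z}\le a^{2y}e^{-(1-1/a)\mathbb EZ}$. Multiplying by $\binom ny\le e^{(a+1)y}$ leaves at most $(y/n)^{\eps y/4}$, whose sum over $y$ is $o(1)$.
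\end{proof}

\begin{lemma}\label{bridge}
Let $L=\lceil30\ln n/\ln\ln n\rceil$. Suppose that all but $o(n)$ vertices of $Z_2\cup Z_3$ are unopened and unused, and open $Z_3$. Then \whp\ we can join $O(n/\ln n)$ disjoint pairs of strong hosts, presented one at a time, by paths of length $L$ through unused strong vertices of $Z_2\cup Z_3$.
\end{lemma}
\begin{proof}
A graph $G$ is {\em $m$-joined} if any two disjoint $m$-sets have an edge between them. A subgraph $S$ of maximum degree at most $k$ is {\em $(k,m)$-extendable} if every set $Y$ with $0<|Y|\le2m$ has at least $(k-1)|Y|-\sum_{v\in Y\cap V(S)}(d_S(v)-1)$ neighbors outside $V(S)$. We use \cite[Corollary 3.12]{M2}: suppose that $G$ is $m$-joined, $S$ is $(k,m)$-extendable, $k\ge3$, $\ell\ge2\lceil\ln(2m)/\ln(k-1)\rceil+1$ and $|S|\le|G|-10km-\ell$. Then any two vertices of degree at most $k/2$ in $S$ can be joined by a path of length $\ell$, with interior outside $S$, whose addition keeps $S$ extendable.

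Take $m=n/\sqrt{\ln n}$, $k=\lfloor\ln^{1/10}n\rfloor$ and $\ell=L-2$. By the union bound, $G_2$ is \whp\ $m$-joined. Let $U_2$ be the unopened unused part of $Z_2$, and $U_3$ the strong unused part of $Z_3$. Let $Y_0\subseteq U_2\cup U_3$ be a largest set of size at most $3m$ with at most $k|Y_0|$ neighbors in $U_3\setminus Y_0$. Joinedness gives $|Y_0|<m$. By maximality, the edgeless graph on $U_2\setminus Y_0$ is $(k,m)$-extendable in $G_2[(U_2\cup U_3)\setminus Y_0]$. Each endpoint finds a new strong neighbor in $U_2\setminus Y_0$ with its auxiliary darts, failing with probability $o(1)^{\eps\mu d_0/2}\le n^{-2}$. Join the two neighbors by the quoted result. The paths have $o(n)$ vertices in total.
\end{proof}

An {\em $h$-route} is a downward path of length $h$ whose last vertex has at most one child.

\begin{lemma}\label{routes}
A rooted forest with $N$ vertices of height at least $h\ge1$ has at least $N/(3h+6)$ disjoint $h$-routes.
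\end{lemma}
\begin{proof}
If $n_h$ vertices have height exactly $h$, there are $n_h$ disjoint routes starting at them. The $N$ vertices split into at most $2n_h$ downward paths in which every vertex but the last has exactly one child of height at least $h$. These contain at least $N/(h+2)-2n_h$ disjoint subpaths with $h+2$ vertices. Follow each subpath to its penultimate vertex. If that vertex has a child of height below $h$, continue through this child to a leaf. The last $h$ edges traversed form a route, and these routes are disjoint. Take the better of the two bounds.
\end{proof}

For $a>0$ write $\sigma(a)=ne^{-a}$ and $h(a)=\lceil a/\ln D\rceil+2$.

\begin{lemma}\label{cover}
Let $a\to\infty$ with $a\le\min\{2\ln^3D,\ln n\}$, and put $m=\lceil2\sigma(a)\rceil$ and $h=h(a)$. Let $F$ be a subforest of $T$ with $o(n)$ vertices, of which only the roots are embedded, at strong hosts. Suppose that $F$ contains every cluster it meets, and contains $m$ disjoint $h$-routes of $T$ avoiding the clusters. Let $X$ be a set of at most $m$ unused vertices, each of them strong with at least $d_0$ unthrown darts or having thrown none. If at most $\zeta n/2$ vertices are not free, then \whp\ we can embed $F$ so as to cover $X$, opening $o(n)$ vertices. Given the earlier history and $G_1,G_2$, the virtual edges created contain any nonempty set $S$ with probability at most $(2e/(n\sqrt a))^{|S|}$.
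\end{lemma}
\begin{proof}
Pad $X$ to size $m$ with random free vertices. Open $X$, and let each of its vertices make $\lceil a\rceil$ recruits. Put $g=\lceil n/(m\sqrt a)\rceil\le D^{h-2}$, and start growing $F$.

When the first vertex of a route gets a host, build below this host a tree of recruits of depth $h-2$, with at most $D$ children per vertex and with $g$ vertices on its last level. Use existing recruits where possible; at most $2g+h$ vertices are needed. Choose at random a vertex $y$ of the last level, a vertex $x\in X$ not chosen before, and a recruit $x'$ of $x$. Declare $yx'$ virtual, and embed the route along the path to $y$ followed by $x'$ and $x$. If the last vertex of the route has a child, another recruit of $x$ hosts it. Then continue growing. In all we open $|F|+O(m(g+h+a))+o(n)=o(n)$ vertices.

Every vertex has at most one recruiter, so it lies on the last level of at most one of these trees. Fix $S$ with $|S|=r$, and one of the $2^r$ ways to write its pairs as $yx'$. Each pair then prescribes the vertex $x$ to be drawn at the moment when $y$ appears. Induction on $m$ shows that $r$ prescribed vertices are all drawn at such moments with probability at most $(m-r)!/m!\le(e/m)^r$. The choices of $y$ and $x'$ contribute a further factor at most $(ga)^{-r}$.
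\end{proof}

\noindent{\bf Proof of Theorem \ref{th1}.} We consider two cases.

\medskip\noindent{\bf Case 1.} $T$ has $o(n)$ non-leaves.

Let $N_j$ be the number of vertices of height at least $j$, and put $D'=(1+\eps/2)d_0$. Every non-root vertex has a parent of greater height. By induction on $j$,
\begin{equation}\label{growth}
N_j\le D'N_{j+1}\qquad\text{whenever } j\le3\ln^2D\text{ and }(D')^j<n .
\end{equation}
(If there are giants, then $N_j=n^{1-o(1)}$ in this range, so their children are negligible.)

For $j\ge1$, let $c_j(u)$ count the children of $u$ of height $j-1$, and $g_j(u)$ those of height at least $j-1$. Let $P_j=\{u:c_j(u)>0\}$ and $\omega_j=D^{j-1}/n$. Put $t_1(u)=D$, and $t_j(u)=\max\{D-g_j(u),\lceil\eps D/3\rceil\}$ for $j\ge2$. The first term is the larger unless $u$ is a giant. For $j\ge 2$, a {\em branch of level $j$} at a host is a recruit together with a complete $D$-ary tree of recruits of depth $j-2$ below it. With $D$ darts per vertex, its last level carries $n\omega_j$ darts. A non-giant $u$ has room for $t_j(u)$ branches.

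The {\em scales} are the numbers $a=a_0(1+\gamma)^k\le(1-\gamma)\ln n$, $k\ge0$, where $a_0=\frac12\ln(1/\eta)$. A scale is {\em terminal} if $N_{h(a)}\ge a^4\sigma(a)$. Let $a^*$ be the first terminal scale, put $\sigma^*=\sigma(a^*)$, and call the smaller scales {\em ordinary}. Since $N_1=o(n)$, we have $a^*\to\infty$. The first scale $a\ge\ln^3D$, if it exists, is terminal, because (\ref{growth}) gives $N_h\ge\sigma D^{-3}(D/D')^h\ge a^4\sigma$. So ordinary scales are below $\ln^3D$. If no scale is terminal, call all scales ordinary and put $\sigma^*=0$. In that event $d_0>\ln^2n$, so there are no giants and no weak vertices.

Let $i(a)$ be the least $i\ge1$ with $D^i\ge e^{(1-\gamma)a}$. Put $f_1(u)=D$ and $k_1(u)=c_1(u)$ for $u\in P_1$.

\begin{claim}
There are integers $0\le f_j(u)\le t_j(u)$ and $0\le k_j(u)\le\min\{f_j(u),c_j(u)\}$, for $j\ge2$ and $u\in P_j$, with the following properties. They vanish unless $j\le i(a)$ for an ordinary scale $a$, and $k_j(u)>0$ whenever $f_j(u)>0$. Moreover,
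\begin{equation}\label{cost}
\sum_{j\ge2}\sum_uf_j(u)\omega_j\le(\ln D)^{O(1)},\qquad\sum_{j\ge2}\sum_uk_j(u)\omega_j=o(1),
\end{equation}
and for every ordinary scale $a$,
\begin{equation}\label{rate}
\sum_{j\le i(a)}\sum_u\min\{f_j(u)\omega_j,\ k_j(u)/\sigma(a)\}\ge(1+0.9\eps)a .
\end{equation}
\end{claim}
\begin{proof}
We treat one scale $a$ and then take pointwise maxima over the $O(\ln\ln D)$ ordinary scales. Write $i=i(a)$ and $\sigma=\sigma(a)$. Then $\sigma\omega_i\le e^{-\gamma a}$ and $1/(D\omega_i)\le\sigma e^{\gamma a}$. For $u\in P_i$ let
$$f(u)=\min\{t_i(u),\lfloor c_i(u)/(\sigma\omega_i)\rfloor\},\qquad S=\{u\in P_i:f(u)=t_i(u)\}.$$
Then $f(u)\omega_i\ge\eps D\omega_i/3$ on $S$, and $f(u)\omega_i\ge c_i(u)/(2\sigma)$ off $S$. For $j\ge 2$ we always take $k_j(u)=\lceil\sigma\omega_jf_j(u)\rceil$.

Suppose first that $\sum f(u)\omega_i\ge2a$. If $i=1$ there is nothing to do. Otherwise choose $f_i\le f$ with $2a\le\sum f_i(u)\omega_i\le2a+1$, and with $f_i(u)\in\{0,f(u)\}$ for all but one $u$. This gives (\ref{rate}).

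Now suppose that $\sum f(u)\omega_i<2a$. Then $|S|\le6a/(\eps D\omega_i)$ and $\sum_{u\notin S}c_i(u)\le4a\sigma$. For every $j\ge i$ there are at most $|P_i|$ vertices of height $j$. Since $a$ is not terminal, $N_i\le a^4\sigma+a|P_i|$. Therefore
$$r:=N_{i-1}-\sum_{u\in S}c_i(u)=N_i+\sum_{u\notin S}c_i(u)\le a^5\Big(\sigma+\frac1{D\omega_i}\Big).$$
In particular $r\omega_i\le1$ and $\ln(n/r)\ge(1-\gamma)a-\ln(2a^5)$.

Place balls of radius $i$ at $S$. If $i=1$, the number of balls plus the number of uncovered vertices is at most $r$. If $i\ge2$, add balls of radius $i-1$ at the other $r-|S|$ vertices counted by $r$; these $r$ balls cover $T$. In both cases (\ref{ball}), with $x=d_0$, gives
$$|S|D\omega_i\ge(1+\eps)(\ln(n/r)-1).$$
This settles $i=1$. For $i\ge2$, take $f_i=f$, and $f_j=t_j$ on $P_j$ for $2\le j<i$. We have $D\omega_{j-1}=\omega_j$ and $\sum_ug_j(u)\le N_{j-1}\le|P_{j-1}|+N_j$. So the sum in (\ref{rate}) telescopes, and is at least
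$$\sum_{j<i}\sum_{u\in P_j}t_j(u)\omega_j+\sum_{u\in S}t_i(u)\omega_i\ge|S|D\omega_i-\sum_{j=2}^iN_j\omega_j .$$
Here $N_i\omega_i\le1$. For $j<i$, (\ref{growth}) gives $N_jD\omega_j\le N_{i-1}\omega_i\le(r+3d_0|S|)\omega_i=O(a)$. The subtracted sum is thus at most $2$, which proves (\ref{rate}).

For (\ref{cost}) only scales with $i\ge2$ matter, and these have $a\ge\ln D$. The support of $f_i$ has size at most $1+O(a)(\sigma+1/(D\omega_i))$. So level $i$ contributes $O(a)$ to the first sum and $O(ae^{-\gamma a}+a/D)$ to the second. Each lower level contributes $O(a)$ and $O(a/D)$, respectively.
\end{proof}

\step{Slots.} Call $f_j(u)\omega_j\le D^j/n$ the {\em rate} of the pair $(u,j)$. Discard all pairs with $u$ within distance $\ln^3D$ of a cluster. Discard the pairs $(u,1)$ for which $u$ has more than $\eps d_0$ non-leaf children. The rate lost is $o(1)$, and the vertices concerned have $o(n)$ leaf children.

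For each $u$ that still has a pair $(u,j)$ of positive rate with $j\ge2$, take the largest such $j$. Designate $k_j(u)$ children of height $j-1$ as {\em spare}. {\em Postpone} the subtrees of the spare children and of all children of height below $j-1$. Discard the other pairs of $u$ and all pairs of postponed vertices.

A vertex of height $h$ has total rate at most $2D^h/n$. The sum of this bound over a giant-free subtree of depth at most $h$ is $O(D^h/n)$, since $d_0\le D/(1+\eps)$. So $u$ causes a loss of $O(k_j(u)\omega_j)$. By (\ref{cost}), the total loss is $o(1)$, and $o(n)$ vertices are postponed.

The {\em slots} of a surviving pair $(u,1)$ are the leaf children of $u$; they share $D$ darts as evenly as possible. The slots of a surviving pair $(u,j)$, $j\ge2$, are its spare children; they share $f_j(u)$ branches as evenly as possible. Let $n\lambda_z$ be the number of darts belonging to slot $z$. Since $\lambda_z\le2f_j(u)\omega_j/k_j(u)$, the sum of $\min\{\lambda_z,2/\sigma\}$ over the slots of a pair is at least its term in (\ref{rate}). So for every ordinary $a$ there are weights $0\le w_a(z)\le\min\{\lambda_z,2/\sigma(a)\}$, supported on slots of level at most $i(a)$, with sum $(1+0.8\eps)a$.

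\step{A reserved region.} If no scale is terminal, put $W=F=\emptyset$. Otherwise write $a=a^*$, $h=h(a)$ and $N=N_h$. The {\em trunk} consists of the vertices $v$ for which $T_v$ has more than $N/a$ vertices of height at least $h$. It is a subtree with at most $a$ leaves. We find $\Omega(a)$ disjoint candidates for a region $W$, each with a subforest $F_0$.

If the trunk has at most $N/2$ vertices, consider the subtrees hanging from it whose roots have height at least $h$. Group them into $\Omega(a)$ regions $W=F_0$, each with at least $N/a$ vertices of height at least $h$.

Otherwise the trunk contains $a$ disjoint unbranched downward paths of $N/(8a)$ vertices that avoid the root. On each, let $v$ be the first vertex. Choose in its second half a subpath of length $L$, from $y$ down to $z$, that avoids the clusters. This is possible since $\sigma^*\ge n^\gamma$, and $\sigma^*=n^{1-o(1)}$ if clusters exist. Put $W=T_v\setminus T_z$. Obtain $F_0$ from $T_v$ by deleting the subtree of the child of $y$ on the path.

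Give each vertex $v'$ the mass $1/n+\sum_{a'}w_{a'}(v')/a'$, summing over ordinary scales $a'$. The total mass is $O(\ln a^*)$, so some candidate $W$ has mass $o(1)$. Fix it and discard the slots in it. Then $|W|=o(n)$, and every ordinary scale $a'$ keeps weight at least $(1+0.7\eps)a'$. Postponed subtrees have depth below $h$, so each lies inside $W$ or misses it.

Let $F$ be $F_0$ minus the clusters not contained in $F_0$. The forest $F_0$ has $\Omega(N/a)$ vertices of height at least $h$. By Lemma \ref{routes} it has $\Omega(a^2\sigma^*)$ disjoint $h$-routes. At least $\lceil2\sigma^*\rceil$ of them avoid $y$ and the clusters, and so lie in $F$.

For $\sigma^*<k\le\eta n$, take the largest scale $a'\le(1-\gamma)\ln(n/k)$. It is ordinary and at least $(1-2\gamma)\ln(n/k)$, and $\sigma(a')\ge2k\ln(n/k)$. So, when the darts of the slots are thrown, Lemma \ref{hall}(ii) shows that \whp
\begin{equation}\label{slots}
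\text{every set $Y$ with $\sigma^*<|Y|\le\eta n$ is hit by more than $2|Y|$ slots.}
\end{equation}
For $|Y|=\Omega(n)$ we have $i(a')=1$, so leaf slots alone suffice.

\step{Step 1.} Grow all of $T$ except the leaf slots, the postponed subtrees and $W$, but including the roots of $F$ and the clusters deleted from $F_0$. If $z$ is defined, it starts a new component. This takes $o(n)$ vertices. The set $X_0$ of opened unused vertices has size at most $\sigma^*$, by Lemma \ref{clusters} and the bound on weak vertices. Let $B$ be the set of unopened vertices.

\step{Step 2.} Let $P$ be the set of hosts of parents of leaf slots. Each member of $P$ throws $D$ darts. For $Y\subseteq B$, let $c(Y)$ be the number of leaf slots whose parent's host hits $Y$. Choose $X_1$ maximizing $|Y|-c(Y)$ subject to $|Y|\le\eta n$, and set it aside. By the remark after (\ref{slots}), $|X_1|=o(n)$. Let $P'\subseteq P$ consist of the hosts hitting $X_1$. Maximality has two consequences.

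(a) The leaf slots below $P'$ can be matched into $X_1$. Otherwise some part of $P'$ hits fewer vertices of $X_1$ than it has slots, and deleting these vertices improves $X_1$.

(b) Every $Y\subseteq B\setminus X_1$ with $|Y|\le\eta n/2$ is hit by members of $P\setminus P'$ with at least $|Y|$ slots in total. Otherwise adding $Y$ improves $X_1$.

\step{Step 3.} Build the branches of all spare slots. By (\ref{cost}) they have $o(n)$ vertices. Each vertex on the last level of a branch reveals which of its first $D$ darts hit $X_1$, and where. With high probability at most $\eps d_0$ of them do, and the others remain available for recruiting.

Join a spare slot to the vertices of $X_1$ hit by its darts, and a leaf slot to those hit by its parent's host. By (\ref{slots}), a maximum matching misses at most $\sigma^*$ vertices of $X_1$. By (a) and augmenting paths, it can be chosen to contain all leaf slots below $P'$. Embed these leaves accordingly. If a spare slot is matched to $x$, embed a longest downward path from it along the branch that hits $x$, ending with a leaf of $T$ at $x$.

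Next, use Lemma \ref{cover} to embed $F$, covering $X_0$ and the unmatched part of $X_1$. If $y$ and $z$ are defined, join their hosts by Lemma \ref{bridge}. Then grow everything that remains, except the leaf slots below $P\setminus P'$.

\step{Step 4.} The set $B'$ of unused vertices lies in $B\setminus X_1$, so darts from $P$ to $B'$ are edges. Its size is the number of remaining leaves. We check Hall's condition for a set $S\subseteq P\setminus P'$ with $k$ leaf slots in total.

Each free vertex opened after Step 2 is uniform among the vertices free at that time. We may therefore take it to be the first free vertex in a random order of $[n]$ that is independent of Step 2. All such vertices lie among the first $\zeta n/2$ in the order. Let $Q$ be $B$ minus this initial segment and the zones. Then $Q$ is independent of the darts of Step 2, $|Q|\ge(1-\zeta)n$, and $Q\setminus X_1\subseteq B'$. Also $S$ does not hit $X_1$.

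By (\ref{psi}) and Lemma \ref{hall}(i), applied with $\eta/2$ in place of $\eta$, the set $S$ hits at least $\min\{k,(1-\eta/2)n\}$ vertices of $B'$. If $k>(1-\eta/2)n$, the set $Y$ of vertices of $B'$ missed by $S$ has size at most $\eta n/2$. Then (b) gives $k\le|B'|-|Y|$. So Hall's condition holds and the embedding can be completed. Lemmas \ref{cover} and \ref{virtual} finish Case 1.

\medskip\noindent{\bf Case 2.} $T$ has at least $\delta n$ non-leaves.

We first find $\delta n/200$ disjoint {\em sites}. If at least $\delta n/100$ vertices have a leaf child, then at least $\delta n/200$ of them have degree at most $400/\delta$. In this {\em leaf case}, a site is such a vertex with one of its leaves. Otherwise we use \cite[Lemma 2.1]{K}: a tree with $N$ vertices and at most $l$ leaves has at least $N/(k+1)-2l+2$ disjoint paths of length $k$ whose vertices all have degree two. Apply it with $k=6$ to the tree of non-leaves, and drop the paths containing the parent of a leaf. In this {\em path case}, a site consists of the middle five vertices $v_0,\dots,v_4$ of such a path, listed downwards.

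\step{Decomposing $T$.} If $d_0>\ln^2n$, put $F=\emptyset$. Otherwise put $a=\ln^3D$, and let $F_0$ be a union of subtrees of children of one vertex $w$, with $n/\ln n\le|F_0|\le2n/\ln n$. Let $F$ be $F_0$ minus the clusters not contained in it. As in (\ref{growth}), $F_0$ has at least $|F_0|/(D')^{h(a)}\ge a^4\sigma(a)$ vertices of height at least $h(a)$. By Lemma \ref{routes}, $F$ has the routes required by Lemma \ref{cover}.

Let $T'=T-F$. Choose a set $K_1$ of $O(1/\nu)$ vertices, including the root and $w$ (if defined), whose deletion from $T'$ leaves components of size at most $\nu n$. By averaging, some union $T_1$ of these components has at most $2\nu n$ vertices and contains at least $\delta\nu n/500$ sites.

Let $H$ be the set of vertices of $T'$ of degree above $\xi^2d_0$ in $T$. Take $K_1$, $H$ and the cluster vertices of $T'$, and close this set under lowest common ancestors. This gives $O(n/\ln n)$ {\em key} vertices. Let $C$ consist of the key vertices and all paths of length at most $L+10$ from a key vertex to its nearest key ancestor. Thus $|C|=o(n)$.

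Put $C^+=C\cup N_{T'}(H)$. Each vertex of $C^+\setminus C$ has exactly one neighbor in $C$. Each component of $T'-C^+$ has one neighbor above it and at most one below it. If it has one below, call the last $L$ edges of the path down to that neighbor a {\em bridge}. The top of the bridge lies in the component. Keep $t=\delta\nu n/1000$ sites in $T_1$ that avoid the key vertices and, in the path case, also $C^+$ and the bridges. In the leaf case, add to $C$ and $C^+$ all of $T_1$ except the $t$ site leaves.

In the path case, let $n_1=|T_1\setminus C^+|\ge5t$. At the start we set aside, together with the zones, a random set $A$ of size $2t$ and a random set $R_0$. We choose the size of $R_0$ so that the union $R$ of these five disjoint sets has size $n_1-\xi n$. Then $|R_0|\ge n_1-3t$. We open $A$ first.

\step{Step 1.} Grow $C$ and the roots of $F$. The {\em throwers} are the hosts of the $t$ site parents in the leaf case, and the strong vertices of $A$ in the path case. Each throws $b$ darts. By Lemma \ref{hall}(ii), \whp\ every set $Y$ with $ne^{-cd_0}\le|Y|\le3\xi n$ is hit by more than $2|Y|$ throwers.

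Let $X_1$ be a largest set of at most $3\xi n$ unopened vertices that is hit by at most $2|X_1|$ throwers. Then $|X_1|<ne^{-cd_0}$. Let $B$ be the set of unopened vertices outside $X_1$. By maximality,
\begin{equation}\label{absorb}
\text{every $Y\subseteq B$ with $|Y|\le2\xi n$ is hit by at least $2|Y|$ throwers.}
\end{equation}
Use Lemma \ref{cover} to embed $F$, covering $X_1$ and all opened unused vertices other than throwers. There are at most $\sigma(a)$ of these, and none if $d_0>\ln^2n$.

\step{Step 2.} We embed $C^+\setminus C$. The hosts of giants, and hosts of vertices of $H$ that have made more than $\eps d_0$ recruits, simply recruit the missing neighbors. This takes $O(\nu n/\eps)$ vertices, with an absolute implied constant. Every other host of a vertex of $H$ throws $D$ darts. Their total demand is at most the number of leaves of $T$ plus $2|H|$, which is below $(1-\eta)n$. Apply (\ref{psi}) and Lemma \ref{hall}(i), with $Q$ the set of strong free vertices. By Hall's theorem, the demands can be met within $Q$.

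The procedure does not know $Q$, but it can find such an assignment as follows. It takes an assignment to free vertices, opens them, drops the weak ones, and repairs the assignment by augmenting paths. It repeats this until no weak vertex appears. Augmenting never releases an assigned vertex, so only weak vertices are wasted.

\step{The rule for the remaining vertices.} Each host now needs at most $\xi^2d_0$ further neighbors. We grow the remaining components from the top down, embedding each bridge by Lemma \ref{bridge} when its top is reached. We recruit within an {\em area} that will always have at least $\xi n/2$ unopened vertices. A host throws $d_0/3$ darts to find all its children in the current area. If this fails, it finds them in $Z_1$ with its auxiliary darts.

The first attempt fails with probability $o(1)$, so \whp\ only $o(n)$ vertices of $Z_1$ are opened. Consequently each attempt in $Z_1$ fails with probability at most $n^{-2}$. At most two areas are used, so there are enough darts.

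\step{Step 3 in the leaf case.} Take the free vertices as the area, and grow everything except the site leaves. At least $t-3\mu n-o(n)$ vertices stay free. The unused vertices form a set $B'\subseteq B$ of size $t$. If the throwers cannot be matched to $B'$, then some set $S$ of throwers misses a set $Y\subseteq B'$ with $|S|+|Y|>t$. By (\ref{absorb}), $|Y|>\xi n$.

With high probability any $\xi n$ throwers hit any set of $\xi n$ vertices, as $4^n(1-\xi)^{b\xi n}=o(1)$. So $s=|S|<\xi n$. The auxiliary darts of the throwers in $Z_1$ have not been thrown. The probability that some $s\le\xi n$ throwers hit fewer than $s$ unused vertices of $Z_1$ is at most
$$\sum_{s\le\xi n}\binom ns^2\Big(\frac{s+o(n)}{\mu n}\Big)^{\eps\mu d_0s/2}=o(1).$$
So the matching exists \whp, and Lemmas \ref{cover} and \ref{virtual} finish this case.

\step{Step 3 in the path case.} With the free vertices as the area, grow all components outside $T_1$. Now $n-n_1$ vertices are used, and only $o(n)$ of them lie in $R$. So the set $M\subseteq B$ of unused vertices outside $R$ has size $\xi n+o(n)$, and all but $o(n)$ of its vertices are free. By (\ref{absorb}) and Hall's theorem, each $x\in M$ can be given two private neighbors among the throwers. We call the resulting three-vertex paths {\em cherries}.

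Now grow $T_1\setminus C^+$ with $R_0$ as the area. At each site, once $v_0$ is embedded, skip $v_1,v_2,v_3$ and put $v_4$ at a random unused thrower outside the cherries. There are always at least $t/2$ choices, and at least $t-o(n)$ vertices of $R_0$ stay unopened.

Exactly $3t$ vertices remain unused: those of the cherries, and some single vertices of $R$. Assign the cherries to random distinct sites as hosts of $v_1v_2v_3$. Assign the single vertices to the other empty positions by a random bijection. Declare all site edges virtual, except those inside cherries. This completes a copy of $T$.

It remains to bound the probability that a set $S$ consists of these new virtual edges. They lie inside $R$ and form paths of length at most four. So $S$ must span at least $5|S|/4$ vertices, and these all lie in $R$ with probability at most $(2\nu)^{5|S|/4}$.

Condition on the history up to the choice of the cherries. Fix the position and direction within its site of each edge of $S$, in at most $8^{|S|}$ ways. Contract the cherries, so that $S$ splits into paths. Consider one with $j$ edges.
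\begin{itemize}
\item If it contains hosts of both $v_0$ and $v_4$, it prescribes one choice of $v_4$, which has probability at most $2/t$, and the positions of $j-1$ objects (cherries or single vertices).
\item If it contains just one of these hosts, it prescribes the positions of $j$ objects.
\item Otherwise, after one of the $t$ sites is chosen, it prescribes the positions of $j+1$ objects.
\end{itemize}
Any $r$ objects take prescribed positions with probability at most $(e/t)^r$. So the conditional probability is at most $(K'/t)^{|S|}$ for an absolute constant $K'$. Altogether we get $(K''\nu^{1/4}/(\delta n))^{|S|}$, with $K''$ absolute.

The choices in Lemma \ref{cover} are made after $R$ is chosen and before the cherries are. So the two bounds multiply, at the cost of a factor $2^{|S|}$ for splitting $S$ between the two kinds of virtual edges. As $\nu$ is small in terms of $\eps$ and $\delta$, Lemma \ref{virtual} applies. \hfill$\Box$

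\bigskip\noindent{\bf Proof of Theorem \ref{th2}.}
We may assume that $\eps<1/2$ and $d=(1-\eps)d^*$, so $d\ge\frac12\ln n$. If $d^*=\ln n$, then \whp\ $G=G(n,p)$ has an isolated vertex. Otherwise $x=(1+\eps)d$ is smaller than $\alpha(T)$ or $\beta(T)$. With high probability $\Delta(G)\le20d$, and $\Delta(G)\le(1+\eps/4)d$ if $d\ge C\ln n$ for a large $C=C(\eps)$.

Suppose that $x<\alpha(T)$. Then for some $y>0$, $T$ has $t>ne^{-y}$ disjoint subtrees with $\rho_x\ge y$. Call a vertex {\em marked} if its degree in $T$ exceeds $x$. Marked vertices exist, so we may assume $d<C\ln n$ and $\Delta(T)\le20d$. Deleting an unmarked leaf increases the rarity, so we consider only subtrees whose leaves are marked.

Let $K=\lceil12/\eps^2\rceil$. A subtree $U$ of positive rarity with $j\le3K$ marked vertices has $O(\ln n)$ edges. So there are $(\ln n)^{O(1)}$ possibilities for its shape and marked degrees. In a copy of $U$ in $G$, a marked vertex has only $O(1)$ edges that lie in the copy or go to other marked vertices. Its remaining edges are independent of those of the other marked vertices. By Chernoff's inequality and (\ref{I}), the expected number of copies of $U$ whose marked vertices have at least the required degrees is at most
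$$n^{1+o(1)}e^{-\rho_d(U)}\le n^{1-j\eps^2/6+o(1)}e^{-\rho_x(U)} .$$

If all $t$ subtrees have at most $3K$ marked vertices, the expected total number of such copies of their shapes is $o(t)$, and Markov's inequality applies. Otherwise split one of them into edge disjoint subtrees, each with between $K$ and $3K$ marked vertices. Some piece has positive rarity. After its unmarked leaves are deleted, its expected number of such copies is $o(1)$.

Suppose now that $x<\beta(T)$. Put $x_1=(1+\eps/2)d$. We claim that \whp\ all balls $B_i$ in $G$, of any radii $r_i\ge0$, satisfy
\begin{equation}\label{union}
\Big|\bigcup B_i\Big|\le\sum x_1^{r_i}+n^{1-c},
\end{equation}
and that the last term may be omitted if $d\ge C\ln n$. The latter case is clear. In the former, call a vertex {\em large} if its degree exceeds $(1+\eps/4)d$. First moment bounds show that \whp\ there are at most $n^{1-2c}$ large vertices. They also give $k=k(\eps)$ such that, for every fixed $r_0$, \whp\ no path of length $r_0$ or less has more than $k$ large vertices. For large $r_0$, at most $(20(r_0+2))^k((1+\eps/4)d)^{r_0}\le((1+\eps/3)d)^{r_0}$ paths of length $r_0$ start at any vertex. Hence a ball of radius $r$ has at most $x_1^r$ vertices once $r$ exceeds some constant. The same holds for smaller balls with no large vertex. The remaining balls cover at most $n^{1-c}$ vertices together, which proves (\ref{union}).

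Fix a family of $s$ balls in $T$, with distinct centers, that violates (\ref{ball}). If $T\subseteq G$, balls with the same radii violate it in $G$. With $w'=\max\{w,1/\ln n\}$, inequality (\ref{union}) then gives $1-e^{-w'}\le(1-\eps/4)w'$. So $w\ge\eps/2$. Put $R=\lfloor w/(2\ln x)\rfloor$. Since $s<ne^{-w}$, the right side of (\ref{union}) is at most $ne^{-w/2}+wn(1-\eps/3)^R+o(n)$. This forces $w\le\ln^3x$. So we may assume $\eps/2\le w\le\ln^3x$.

Fix centers $v_i$ in $G$. Explore the union $J$ of the balls of radii $r_i-1$, exposing only pairs that meet the balls of radii $r_i-2$. If (\ref{union}) holds, then $|J|=o(n)$ and $d|J|/n\le(1-\eps/2)w$. Given the exploration, the vertices outside $J$ are uncovered independently, each with probability at least $e^{-d|J|/n}$. Put $M=ne^{-(1-\eps/2)w}$. By Chernoff's inequality, fewer than $ne^{-w}$ vertices are uncovered with probability at most $e^{-cM}$.

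Let $\sigma=\min\{ne^{-w},wn/x\}$. Then $1\le s\le\sigma\le n/\sqrt x$, and all radii are at most $\ln n$. So there are at most $\binom ns(\ln n)^s=\exp(O(\sigma\ln(n/\sigma)))$ ways to place the family. Since $M\ge\sigma(n/\sigma)^{\eps/2}$, the union bound completes the proof. \hfill$\Box$

\bigskip\noindent{\bf Proof of Corollary \ref{cor}.}
We may replace $\Delta$ by $\max\{\Delta,\sqrt{\ln n}\}$, so that $\Delta\to\infty$. We have $d\ge np$ and $\alpha(T)\le\Delta$. So it suffices to show that $\beta(T)\le x=(1+\eps/2)\Delta\ln\Delta$.

Suppose that some family violates (\ref{ball}), so $u+s<ne^{-w}$. A ball of radius $r$ has at most $(\Delta+1)^r$ vertices. Hence $1-e^{-w}\le w(\Delta+1)/x$, which gives $w\ge\ell:=(1+\eps/4)\ln(\Delta+1)$. Put $R=\lfloor w/\ell\rfloor\ge1$. The balls of radius at most $R$ cover at most $ne^{-w}(\Delta+1)^R=o(n)$ vertices. The others cover at most $wn(\ln\Delta)^{-R-1}=o(n)$ vertices. This contradicts $u<ne^{-w}=o(n)$. \hfill$\Box$

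\section{Concluding remarks}
Theorems \ref{th1} and \ref{th2} show that, to first order, isolated vertices, rare subtrees and economical covers are the only reasons for a given spanning tree to be absent from $G(n,p)$. Balls of radius above one are needed for this. For example, let the root have $k=\sqrt{n\ln n/2}$ children, with equally many leaves below each. Unit balls force only $d\ge(1+o(1))k$, while a single ball of radius two forces $d\ge(\sqrt2-o(1))k$.

Our proof treats one tree at a time. We have not proved that $G(n,p)$ \whp\ contains all trees with $d^*(T)\le(1-\eps)d$ simultaneously. The argument also gives no information on lower order terms of the threshold.

Finally, Lemma \ref{virtual} is not constructive. It would be interesting to find a copy of $T$ in polynomial time whenever $d\ge(1+\eps)d^*(T)$.

\end{document}
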